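\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Rigidity of $(O(V\oplus U),O(V))$ over a number field]
{Rigidity of the pair $(O(V\oplus U),O(V))$\\ over a number field}
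\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W=V\oplus U$ be a quadratic space over a number field $F$, with $V$ large
compared to $U$. Let $\Gamma$ be an $S$-congruence subgroup of $\Spin(W)$,
possibly the whole group of rational points. We consider arbitrary unitary
representations of the discrete group $\Gamma$ and prove that, once the
adelically continuous part is removed, vectors fixed by the stabilizers of two
transversal copies of $U$ are orthogonal.

For anisotropic $U$ we deduce that every unitary representation generated by
vectors fixed by the stabilizer of $U$ is a sum of representations induced from
stabilizers of subspaces of $U$. This is an analogue of character rigidity in
which the diagonal subgroup is replaced by an orthogonal one. In particular we
find all spherical functions of the pair $(O(V\oplus F),O(V))$ when
$\dim V\geq 7$, and extend Schoenberg's theorem to rational spheres.
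\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field with ring of adeles $\A$. Let $(W,Q)$ be a
nondegenerate quadratic space of dimension $n$ over $F$, and put $G=\Spin(W)$.
Let $S$ be a set of places, finite or infinite, that contains the archimedean
ones. Fix an open subgroup $\cG=\prod'_u\cG_u$ of $G(\A)$, with $\cG_u=G(F_u)$
for $u\in S$ and $\cG_u$ compact for $u\notin S$, and set
$$\Gamma=G(F)\cap\cG .$$
For a subspace $R\subset W$ we write $G_R$ and $\Gamma_R$ for its pointwise
stabilizers, and $\Gamma_{[R]}$ for its setwise stabilizer in $\Gamma$.

Fix an orthogonal decomposition $W=V\oplus U$ with $\dim U=k\geq1$. We assume
throughout that
\begin{equation}\tag{$*$}\label{star}
n\geq 5k+3,\quad\text{and $V$ has Witt index $>k$ over $F_v$ for some $v\in S$.}
\end{equation}
The second condition follows from the first if $S$ contains a finite or a complex
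place. We fix such a $v$ and denote by $\A^v$ the adeles away from $v$.

Let $\pi$ be a unitary representation of the discrete group $\Gamma$, or of a
subgroup of it. A vector $\xi$ is \emph{continuous} if
$\gamma\mapsto\pi(\gamma)\xi$ is continuous for the topology induced from
$G(\A^v)$. We call $\pi$ \emph{singular} if it has no nonzero continuous vector.
The continuous vectors form a closed invariant subspace, and its orthogonal
complement is singular. Our main result is the following.

\begin{theorem*}[A]
Let $\pi$ be a singular unitary representation of $\Gamma$. Let $U'\subset W$ be
a subspace isometric to $U$ with $U\cap U'=0$. Then every vector fixed by
$\Gamma_U$ is orthogonal to every vector fixed by $\Gamma_{U'}$.
\end{theorem*}

From it we obtain the structure of the distinguished representations. Let $D$ be
the set of real places at which $V$ is definite, and put
$G_D=\prod_{u\in D}G(F_u)$. Let $\A^S$ be the adeles away from $S$.

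\begin{theorem*}[B]
Suppose that $U$ is anisotropic over $F$. Let $\pi$ be a unitary representation
of $\Gamma$ generated by its $\Gamma_U$-fixed vectors. Then
$$\pi\cong\bigoplus_R\Ind_{\Gamma_{[R]}}^{\Gamma}\rho_R ,$$
where $R$ runs over the subspaces of $U$ up to $\Gamma$-conjugacy, and $\rho_R$
is a unitary representation of $\Gamma_{[R]}$ whose restriction to $\Gamma_R$ is
continuous for the topology induced from $G_D\times G(\A^S)$.
\end{theorem*}

For example, if $D$ is empty then $\rho_R|_{\Gamma_R}$ is a sum of
representations of finite congruence quotients. If $k=1$, then $\pi$ is the sum
of a continuous representation and a subrepresentation of a multiple of
$\ell^2(\Gamma/\Gamma_U)$. For the full orthogonal group the case $k=1$ takes the
following form.

\begin{theorem*}[C]
Let $\dim V\geq7$ and $W=V\oplus Fe$ with $Q(e)=1$. Let $X$ be the quadric
$\{Q=1\}$ and put $X_D=\prod_{u\in D}X(F_u)$. The $O(W)$-invariant positive
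definite kernels on $X(F)$ are exactly the kernels
$$K(x,x')=K_c(x,x')+\alpha\,\mathbf 1_{x=x'}+\beta\,\mathbf 1_{x=-x'},$$
where $\alpha\geq|\beta|$ are real numbers and $K_c$ is a continuous positive
definite kernel on $X_D$ invariant under $\prod_{u\in D}O(W\otimes F_u)$. This
decomposition is unique.
\end{theorem*}

Passing to extremal kernels, we get the list of irreducible unitary
representations of the countable group $O(W)$ that have a nonzero $O(V)$-fixed
vector. It consists of the even and the odd part of $\ell^2(X(F))$, and of the
tensor products over $u\in D$ of the classical spherical representations of
$O(W\otimes F_u)$.

The proof of Theorem A is the same for isotropic and anisotropic $W$. We induce
$\pi$ to $\cG$ and form theta series with values in $\pi$. By the Howe--Moore
theorem, the matrix coefficients of a $\Gamma_U$-fixed vector vanish on average.
We then compare these averages with averages over the stabilizer of a second copy
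of $U$, using the mass formula and a matching of local orbital integrals. The
latter averages control individual coefficients.

\begin{remark}
Over a local field, $(O(V\oplus F),O(V))$ is a Gelfand pair by \cite{AGS} and the
earlier work cited there, and a strong Gelfand pair by \cite{AGRS,SZ}. The
Gelfand property of complex symmetric pairs was proved recently in \cite{LXY,Ge}.
These results rest on the local theory of invariant distributions, which has no
counterpart for $\Gamma$.

For arithmetic groups the closest results concern the pair formed by
$\Gamma\times\Gamma$ and its diagonal, whose spherical functions are the
characters of $\Gamma$. Their rigidity was established in
\cite{Bek,PT,BH,BBHP}, among other works. Subgroups containing a smaller
arithmetic group, which correspond to permutation representations, are studied in
\cite{CV}. Theorem B also resembles the classification of tame representations of
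infinite-dimensional orthogonal groups \cite{Ols}. To our knowledge it has not
been obtained before, even for $k=1$.

Several ideas in the proof are borrowed. The detection of continuous vectors by
induction goes back to Margulis, see \cite{Sha}. Mixing on homogeneous varieties
is used as in \cite{EM}, and the mass formula as in \cite{BR}. The comparison is
modelled on Jacquet's relative trace formula. The use of Bessel's inequality is
standard in character rigidity, see \cite{Bek,PT}.
\end{remark}

\begin{remark}
We do not claim that the bounds in \eqref{star} are optimal, and we do not treat
isotropic $U$ in Theorem B. Some condition on the Witt index is needed. Indeed,
let $F=\Q$, $S=\{\infty\}$, $Q=w_1^2+\dots+w_{n-1}^2-w_n^2$ and $U=\Q e_1$, and
let $\Gamma$ act trivially modulo $2$. The hyperplanes $x^\perp$,
$x\in\Gamma e_1$, are disjoint or equal in hyperbolic space, so they are the
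edges of a tree. For $0<r<1$ the kernel $r^{d(x,x')}$ is positive definite
\cite{Haa} and nowhere zero. It tends to $0$ along $(x,\gamma^{j!}x)$ for any
$\gamma$ that is hyperbolic on the tree, although $\gamma^{j!}\to1$ in $G(\A^v)$.
This is incompatible with the conclusion of Theorem A.
\end{remark}

\section{From orthogonality to representation theory}

In this section we deduce Theorems B and C from Theorem A. We use strong
approximation and the Howe--Moore theorem, which are recalled in
Section~\ref{basic}.

Let $(\pi,\cH)$ be a unitary representation of $\Gamma$. For a nondegenerate
subspace $R$, let $\cH(R)$ be the space of continuous vectors of
$\pi|_{\Gamma_R}$, and let $P_R$ be the orthogonal projection onto it. Let
$\cF(R)\subset\cH(R)$ be the space of $\Gamma_R$-fixed vectors. The projection
$P_R$ commutes with $\Gamma_R$, so it preserves $\cF(U_1)$ whenever
$R\subset U_1$. If $U_1$ is isometric to $U$, then $U_1^\perp\cong V$ by Witt's
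theorem, so $U_1$ satisfies \eqref{star} as well.

\begin{lemma}\label{places}
Let $\cN\subset\cH(R)$ be a closed $\Gamma_R$-invariant subspace. Suppose that
$\cN$ is topologically spanned by vectors each of which lies in $\cF(U_1)$ for
some $U_1\supset R$ isometric to $U$. Then the action of $\Gamma_R$ on $\cN$ is
continuous for the topology induced from $G_D\times G(\A^S)$.
\end{lemma}

\begin{proof}
The action extends to the closure of $\Gamma_R$ in $G(\A^v)$. By strong
approximation this closure is $\prod'_{u\neq v}(\cG_u\cap G_R(F_u))$. For the
same reason a vector in $\cN\cap\cF(U_1)$ is fixed by $G_{U_1}(F_u)$ for all
$u\in S\setminus\{v\}$. If $u\notin D$ this group is noncompact, so the vector is
fixed by $G_R(F_u)$ by the Howe--Moore theorem. Thus all factors with
$u\in S\setminus(D\cup\{v\})$ act trivially on $\cN$.
\end{proof}

\begin{lemma}\label{square}
Let $U$ be anisotropic. For $i=1,2$ let $U_i$ be a $\Gamma$-translate of $U$, let
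$R_i\subset U_i$, and let $\xi_i\in\cF(U_i)\cap\cH(R_i)$. Put $R=R_1\cap R_2$.
Then
$$\ip{\xi_1}{\xi_2}=\ip{P_R\xi_1}{P_R\xi_2}.$$
\end{lemma}

\begin{proof}
All subspaces of $U_i$ are nondegenerate. If $\dim R=k$ there is nothing to
prove, so assume $\dim R<k$.

The condition $g_1U_1\cap g_2U_2=R$ is Zariski open on $G_{R_1}\times G_{R_2}$.
We check that it can be satisfied over $\bar F$. The orthogonal complement of a
subspace of dimension at most $2k$ contains a nondegenerate subspace of dimension
$n-4k>k$. So we can choose $g_1$ moving $U_1\cap R_1^\perp$ into
$(R_1+R_2)^\perp$, and then $g_2$ moving $U_2\cap R_2^\perp$ into
$(g_1U_1+R_2)^\perp$. Then $g_1U_1+g_2U_2$ has dimension $2k-\dim R$, as
required.

By strong approximation, the elements of $\Gamma_{R_i}$ in any neighbourhood of
$1$ in $G(\A^v)$ are Zariski dense in $G_{R_i}$. Hence there are
$\gamma_i\in\Gamma_{R_i}$, arbitrarily close to $1$, with
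$\gamma_1U_1\cap\gamma_2U_2=R$. The subspaces $\gamma_iU_i\cap R^\perp$ of
$R^\perp$ are isometric, meet trivially, and satisfy \eqref{star} in $R^\perp$.
Theorem A, applied to the singular representation of
$\Gamma_R\subset\Spin(R^\perp)$ on $\cH(R)^\perp$, gives
$$\ip{\pi(\gamma_1)\xi_1}{\pi(\gamma_2)\xi_2}
=\ip{P_R\pi(\gamma_1)\xi_1}{P_R\pi(\gamma_2)\xi_2}.$$
Now let $\gamma_i\to1$ and use $\xi_i\in\cH(R_i)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
For a translate $U_1$ of $U$ and a subspace $R\subset U_1$, put
$$\cN(U_1,R)=\{\xi\in\cF(U_1)\cap\cH(R):\ P_{R'}\xi=0\text{ for all }
R'\subsetneq R\}.$$
Since $P_{R'}$ preserves $\cF(U_1)$, this is the orthogonal complement in
$\cF(U_1)\cap\cH(R)$ of the spaces $\cF(U_1)\cap\cH(R')$, $R'\subsetneq R$. By
induction on dimension, $\cF(U_1)$ is topologically spanned by the spaces
$\cN(U_1,R)$, $R\subset U_1$.

Let $\cN(R)$ be the closed span of the $\cN(U_1,R)$ over all translates
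$U_1\supset R$. These spaces span $\cH$, and
$\pi(\gamma)\cN(R)=\cN(\gamma R)$. If $R_1\neq R_2$, then $R_1\cap R_2$ is a
proper subspace of one of them, so $\cN(R_1)\perp\cN(R_2)$ by Lemma~\ref{square}.
Hence $\pi$ is the sum of the representations induced from the actions $\rho_R$
of $\Gamma_{[R]}$ on $\cN(R)$, one for each orbit of subspaces. The continuity of
$\rho_R|_{\Gamma_R}$ is Lemma~\ref{places}.
\end{proof}

\begin{proof}[Proof of Theorem C]
The listed kernels are clearly invariant and positive definite. Uniqueness holds
because a continuous kernel that vanishes at all rational pairs with
$x'\neq\pm x$ is zero.

Conversely, write a given kernel as $K(x,x')=\ip{\xi_x}{\xi_{x'}}$, where the
vectors $\xi_x$ span a unitary representation $\pi$ of $O(W)$ and
$\pi(g)\xi_x=\xi_{gx}$. Take for $S$ the set of all places and for $v$ a finite
place, so that $\Gamma=G(F)$ and \eqref{star} holds. Conjugation by $O(W)$ is
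continuous on $G(\A^v)$, so the space of continuous vectors is $O(W)$-invariant.
Accordingly $\xi_x=\xi^c_x+\xi^s_x$ and $K=K_c+K_s$.

By Theorem A, $K_s(x,x')=0$ unless $x'=\pm x$. Thus $K_s$ has the stated form,
and positivity gives $\alpha\geq|\beta|$.

By Lemma~\ref{places} with $R=0$, the action of $\Gamma$ on the span of the
$\xi^c_x$ extends to $G_D$. The vector $\xi_x^c$ is fixed by the closure of
$\Gamma_{Fx}$, which is the stabilizer of $x$ in $G_D$. For $u\notin D$ the group
$G(F_u)$ is transitive on $X(F_u)$; at a real place this holds because $X(F_u)$
is connected. So by Theorem~\ref{mass}(1) below, each $G_D$-orbit in $X_D$ is
open and contains exactly one $\Gamma$-orbit of $X(F)$. It follows that
$x\mapsto\xi_x^c$, and with it $K_c$, extends continuously to $X_D$.

The extension is invariant under $SO(W)$, which is dense in
$\prod_{u\in D}SO(W\otimes F_u)$. Finally, $SO(W\otimes F_u)$ and
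$O(W\otimes F_u)$ have the same orbits on pairs of vectors, because any pair is
fixed by a reflection.
\end{proof}

Combining Theorem C with Schoenberg's description \cite{Sch} of the continuous
kernels on a sphere gives the following.

\begin{corollary}
Let $n\geq8$ and let $f$ be any function on $\Q\cap[-1,1]$. The kernel
$f(x\cdot x')$ is positive definite on the rational points of the unit sphere in
$\mathbb R^n$ if and only if
$$f=\sum_{j\geq0}a_jC_j+\alpha\,\mathbf 1_{\{1\}}+\beta\,\mathbf 1_{\{-1\}},
\qquad a_j\geq0,\quad\sum_j a_j<\infty,\quad\alpha\geq|\beta|,$$
where $C_j$ are the Gegenbauer polynomials of index $(n-2)/2$, normalized by
$C_j(1)=1$.
\end{corollary}

\begin{remark}
For measurable isotropic kernels on Euclidean space, continuity off the diagonal
is proved in \cite{GS}. Measurability carries no information on a countable set,
and in the corollary its role is played by arithmetic.
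\end{remark}

\section{Basic results on spin groups}\label{basic}

In this section $E$ is a nondegenerate quadratic space over $F$ of dimension
$m\geq7$ that is isotropic over $F_v$, and $J=\Spin(E)$. We fix an open subgroup
$\cJ\subset J(\A)$ containing $J(F_v)$, and put $\Lambda=J(F)\cap\cJ$.

Strong approximation says that $J(F)J(F_v)$ is dense in $J(\A)$
\cite[Theorem 7.12]{PR}. It holds for spin groups of all dimensions $\geq5$ that
are isotropic at $v$. In particular $\Lambda\backslash\cJ=J(F)\backslash J(\A)$.
We give this space the Tamagawa measure, which has total mass $1$ \cite{W1}.

Let $l\geq1$ satisfy $m\geq2l+3$, and let $B$ be an invertible symmetric
$l\times l$ matrix over $F$. We denote by $Y=Y(E,B)$ the variety of $l$-tuples in
$E$ with Gram matrix $B$.

Choose Haar measures on the $F_u$ so that $\cO_u$ has mass $1$ for almost all $u$
and $\A/F$ has mass $1$. Use a basis of $E$, and the entries on and above the
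diagonal of a symmetric matrix, as coordinates. The Gram map is a submersion at
every linearly independent tuple. So its fibre $Y(F_u)$ carries a quotient
measure, given by an invariant gauge form. Integrals over $Y(F_u)$ and $Y(\A)$
refer to these measures and their product.

\subsection{Local densities}

Let $u\nmid2$ be a finite place with residue field $\mathbb F_q$, at which the
chosen basis spans a self-dual lattice $L$ and $\cO_u$ has mass $1$. A tuple in
$L$ is \emph{primitive} if its reduction is linearly independent. Implied
constants depend only on $m$.

\begin{lemma}\label{density}
Let $B$ be integral at $u$. The primitive tuples in $Y(\cO_u)$ form one orbit of
$\Spin(L)$, of measure $1+O(q^{-3/2})$. The other tuples in $Y(\cO_u)$ have total
measure $O(q^{-3})$. There are none if $B$ is unimodular.
\end{lemma}

\begin{proof}
We count independent tuples $(w_1,\dots,w_l)$ in $\mathbb F_q^m$ with a given
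Gram matrix. Once $w_1,\dots,w_{i-1}$ are chosen, $w_i$ lies in an affine space
of dimension $m-i+1$. It satisfies one quadratic equation there, whose quadratic
part has rank at least $m-2i+2$. This leaves $q^{m-i}(1+O(q^{i-m/2}))$ choices,
of which at most $q^{i-1}$ are dependent. Since the Gram map is smooth at
primitive tuples, their measure is $1+O(q^{l-m/2})$.

By Witt's theorem the spin group over $\bar{\mathbb F}_q$ is transitive on
independent tuples with a given Gram matrix, and the orbit map is smooth. The
stabilizer is connected, being an extension of a spin group in at least
$m-2l\geq3$ variables by a connected unipotent group. Transitivity of $\Spin(L)$
follows from Lang's theorem and Hensel's lemma.

Any tuple in $Y(\cO_u)$ is $p_0M$, with $p_0$ primitive and $M$ a nonsingular
integral matrix that is unique modulo $GL_l(\cO_u)$ on the left. The tuples with
a given $M$ have measure $O(|\det M|^{m-l-1})$ by the first paragraph. The sum of
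$|\det M|^{m-l-1}$ over the nontrivial classes is
$$\prod_{i=0}^{l-1}\bigl(1-q^{\,i-(m-l-1)}\bigr)^{-1}-1=O(q^{2l-m}).$$
The last assertion of the lemma is clear.
\end{proof}

\subsection{The mass formula}

\begin{theorem}\label{mass}\
\begin{enumerate}
\item Every $J(\A)$-orbit in $Y(\A)$ is open and contains exactly one
$J(F)$-orbit of $Y(F)$. At a finite place $u$ the group $J(F_u)$ is transitive on
$Y(F_u)$.
\item For $\Phi\in C_c(Y(\A))$,
$$\int_{\Lambda\backslash\cJ}\sum_{p\in Y(F)}\Phi(g^{-1}p)\,dg=\int_{Y(\A)}\Phi .$$
\item Suppose that the orthogonal complement of a tuple in $Y(F)$ is isotropic
over $F_v$. Then every $\cJ$-orbit in $Y(\A)$ contains exactly one
$\Lambda$-orbit of $Y(F)$.
\item For $\Phi\in C_c(E(\A)^l)$, the function $\sum_{p\in E^l}\Phi(g^{-1}p)$ is
integrable on $\Lambda\backslash\cJ$.
\end{enumerate}
\end{theorem}

\begin{proof}
The stabilizer $M$ of a rational tuple is a spin group in $m-l\geq5$ variables.
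Part (1) is the Hasse principle for $Y$. It combines the Hasse--Minkowski theorem
and real approximation with two facts: $H^1(F_u,M)$ is trivial for finite $u$,
and $H^1(F,M)\to\prod_{u|\infty}H^1(F_u,M)$ is injective
\cite[Theorems 6.4 and 6.6]{PR}. Part (2) follows from (1) by unfolding, since
$M$ has Tamagawa number $1$. See \cite{W1,BR} for both parts.

In (3), existence follows from (1) and $J(\A)=\cJ J(F)$. Suppose that $p$ and
$jp$ are both rational, with $j\in\cJ$. By (1), $jp=\gamma p$ for some
$\gamma\in J(F)$. Strong approximation for the stabilizer $M$ of $p$ gives
$\gamma^{-1}j=\mu j'$ with $\mu\in M(F)$ and $j'\in\cJ\cap M(\A)$. Then
$\gamma\mu\in\Lambda$ carries $p$ to $jp$.

Part (4) is Weil's criterion \cite[Th\'eor\`eme 1]{W2}, which gives convergence
when $m-r>l+1$, where $r\leq m/2$ is the Witt index of $E$ over $F$. The
criterion is checked on a Siegel set in terms of roots and weights, so it applies
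to the spin group as well as to the orthogonal group.
\end{proof}

\subsection{Mixing}\label{mixing}

The Howe--Moore theorem \cite{HM} states that, in a unitary representation of
$J(F_v)$ without nonzero invariant vectors, all matrix coefficients vanish at
infinity. The same holds at every other place where $E$ is isotropic.

Let $(\pi,\cH)$ be a separable unitary representation of $\Lambda$. Let $\Pi$ be
the space of functions $\Theta:\cJ\to\cH$ that satisfy
$\Theta(\gamma g)=\pi(\gamma)\Theta(g)$ for $\gamma\in\Lambda$ and have square
integrable norm on $\Lambda\backslash\cJ$. The group $\cJ$ acts on it by right
translation. Let $P$ be the orthogonal projection onto the $J(F_v)$-fixed
vectors. Fix $a\in J(F_v)$ with $a^j\to\infty$. Then $\Pi(a^j)\to P$ weakly.

Suppose now that $m\geq4k+3$. Let $Y=Y(E,B)$ with $l=k$, and let $\cY$ be a
$\cJ$-orbit in $Y(\A)$. Suppose we are given unit vectors $\xi_x\in\cH$, for
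$x\in Y(F)\cap\cY$, such that $\pi(\gamma)\xi_x=\xi_{\gamma x}$. For
$\phi\in C_c(\cY)$ and $\Phi\in C_c(\cY^2)$ put
\begin{align*}
\theta_\phi(g)&=\sum_x\phi(g^{-1}x)\,\xi_x,\qquad
\Phi_j(x,x')=\Phi(x,a^{-j}x'),\\
I_Y(\Phi)&=\int_{\Lambda\backslash\cJ}\sum_{x,x'}\ip{\xi_x}{\xi_{x'}}\,
\Phi(g^{-1}x,g^{-1}x')\,dg .
\end{align*}
Let $\theta^0_\phi$ and $I^0_Y$ be the same objects for the trivial
representation, with all $\xi_x=1$. By Theorem~\ref{mass}(4) with $l=2k$, the
integrals converge absolutely and $\theta_\phi\in\Pi$.

\begin{lemma}\label{limit}
Let $j\to\infty$.
\begin{enumerate}
\item For real $\phi,\phi'\in C_c(\cY)$ we have
$$I_Y\bigl((\phi\otimes\phi')_j\bigr)\to\ip{P\theta_\phi}{P\theta_{\phi'}},
\qquad I^0_Y\bigl((\phi\otimes\phi')_j\bigr)\to\int\phi\cdot\int\phi' .$$
\item If $\pi$ is singular, then $I_Y(\Phi_j)\to0$ for every
$\Phi\in C_c(\cY^2)$.
\end{enumerate}
\end{lemma}

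\begin{proof}
We have $I_Y((\phi\otimes\phi')_j)=\ip{\theta_\phi}{\Pi(a^j)\theta_{\phi'}}$,
which gives the first limit. For the trivial representation, $P$ is integration
over $\Lambda\backslash\cJ$, by strong approximation. So the second limit follows
from Theorem~\ref{mass}(2).

Suppose that $P\neq0$. Convolving a fixed vector with a suitable element of
$C_c(\cJ)$, we get a nonzero continuous function $\Theta\in\Pi$ that does not
depend on the component at $v$. The identity
$\pi(\gamma)\Theta(g)=\Theta(\gamma g)$ shows that its values are continuous
vectors. Hence $P=0$ for singular $\pi$, and (2) holds for finite sums of
products of functions.

A general $\Phi$ is a uniform limit of such sums supported in $C\times C$, for a
fixed compact set $C$. Take $\chi\in C_c(\cY)$ nonnegative and equal to $1$ on
$C$. For $\Psi$ supported in $C\times C$, the Cauchy--Schwarz inequality gives
$|I_Y(\Psi_j)|\leq\|\theta^0_\chi\|^2\sup|\Psi|$ for all $j$. This proves (2).
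\end{proof}

\section{Proof of Theorem A}

Let $\pi$ be singular, and let $\xi$ be a unit vector fixed by $\Gamma_U$. As
$\Gamma$ is countable, we may assume that $\pi$ is separable. We use the
following notation.

\begin{itemize}
\item $x_0$ is a basis of $U$, with Gram matrix $A$, and $X=Y(W,A)$. For
$x\in X(F)$ we write $G_x$ and $\Gamma_x$ for the stabilizers of $x$.
\item $t(x,x')\in\Mat_k$ is the matrix of inner products of the tuples $x$ and
$x'$.
\item $t\in\Mat_k$ is \emph{regular} if
$B_t=\left(\begin{smallmatrix}A&t\\t^{T}&A\end{smallmatrix}\right)$ is
invertible. In that case $X_t=Y(W,B_t)\subset X^2$. The measures on the $X_t$ are
the fibre measures of the product measure on $X^2$ under the map $t$.
\item $\cX=\cG x_0\subset X(\A)$. By Theorem~\ref{mass}(3),
$X(F)\cap\cX=\Gamma x_0$.
\item $\xi_{\gamma x_0}=\pi(\gamma)\xi$ for $\gamma\in\Gamma$.
\end{itemize}

The main step is the following special case.

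\begin{theorem}\label{regular}
If $x,y\in\Gamma x_0$ and $t(x,y)$ is regular, then $\ip{\xi_x}{\xi_y}=0$.
\end{theorem}

\begin{proof}[Theorem \ref{regular} implies Theorem A]
Choose a basis $y$ of $U'$ with Gram matrix $A$, and let $\eta$ be fixed by
$\Gamma_y$. The projection $z$ of $x_0$ to $y^\perp$ is linearly independent,
because $U\cap U'=0$.

Over $\bar F$, the $G_y$-orbit of $z$ consists of all independent tuples in
$y^\perp$ with the same Gram matrix. Since $\dim y^\perp\geq4k$, it contains a
tuple $z'$ such that $(z,z')$ is independent. The Gram map is a submersion at
$(z,z')$, so the map $(g,g')\mapsto t(gx_0,g'x_0)$ from $G_y^2$ to $\Mat_k$ is
dominant.

The group $\Gamma_y$ is Zariski dense in $G_y$, by strong approximation. Hence
for every $N$ there are $x_1,\dots,x_N\in\Gamma_yx_0$ with $t(x_i,x_{i'})$
regular for $i\neq i'$. The vectors $\xi_{x_i}$ are orthonormal by
Theorem~\ref{regular}, and $\ip{\xi_{x_i}}{\eta}=\ip{\xi}{\eta}$ for all $i$.
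Bessel's inequality gives $N|\ip{\xi}{\eta}|^2\leq\|\eta\|^2$. Therefore
$\ip{\xi}{\eta}=0$.
\end{proof}

\subsection{Two geometric expansions}

Let $t\in\Mat_k(F)$ be regular. The orthogonal complement of a pair in $X_t(F)$
has codimension $k$ in a space isometric to $V$. By \eqref{star} it is isotropic
over $F_v$. Theorem~\ref{mass}(3) therefore shows that there is a unique
$\cG$-invariant function $h_t$ on $X_t(\A)\cap\cX^2$ such that
$$h_t(x',x'')=\ip{\xi_{x'}}{\xi_{x''}}\quad\text{for all rational pairs }
(x',x'').$$
It is locally constant, and $|h_t|\leq1$.

Fix $x,y$ as in Theorem~\ref{regular}, and put $f=\ip{\xi_x}{\xi_y}$. Set
$$J=G_y=\Spin(y^\perp),\qquad\cJ=\cG\cap J(\A),\qquad\Lambda=\Gamma_y,$$
$$Z=\{x'\in X:\ t(x',y)=t(x,y)\},\qquad\cZ=\cJ x\subset\cX .$$
If $x'\in Z(F)\cap\cZ$, then $(x',y)$ lies in the $\cG$-orbit of $(x,y)$. Hence
\begin{equation}\label{const}
\ip{\xi_{x'}}{\xi_y}=f\qquad\text{for all }x'\in Z(F)\cap\cZ .
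\end{equation}

All points of $Z$ have the same projection to the span of $y$. Projection to
$y^\perp$ thus identifies $Z$ with $Y(y^\perp,A')$ for some matrix $A'$, which is
invertible because $t(x,y)$ is regular. This projection changes the matrix of
inner products of a pair by the constant $A'-A$.

Call $t$ \emph{very regular} if $t$ is regular and the matrix
$$B'_t=\begin{pmatrix}A'&t-A+A'\\(t-A+A')^{T}&A'\end{pmatrix}$$
is invertible. In that case $Z_t=Z^2\cap X_t$ is identified with
$Y(y^\perp,B'_t)$.

Since $\dim y^\perp\geq4k+3$, Section~\ref{basic} applies both to $(G,X)$ and to
$(J,Z)$. Choose a hyperbolic pair $e_+,e_-$ in $y^\perp\otimes F_v$, and let
$W_0$ be its orthogonal complement in $W\otimes F_v$. Choose $a\in J(F_v)$ that
acts trivially on $W_0$ and multiplies $e_\pm$ by $\lambda^{\pm1}$, with
$|\lambda|>1$. We use this element $a$ for both groups.

Let $\Phi\in C_c(\cX^2)$ and $\Psi\in C_c(\cZ^2)$. Suppose that, at some place
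$u\neq v$, the map $t$ takes only very regular values on their supports. Applying
Theorem~\ref{mass}(2) for each value of $t$ gives
\begin{equation}\label{geom}
I_X(\Phi_j)=\sum_t\int_{X_t(\A)}h_t\Phi_j,\qquad
I_Z(\Psi_j)=\sum_t\int_{Z_t(\A)}h_t\Psi_j,
\end{equation}
where $t$ runs over the very regular elements of $\Mat_k(F)$. The second formula,
with $h_t$ replaced by $1$, computes $I^0_Z(\Psi_j)$. Note that the same
functions $h_t$ occur in both expansions.

\subsection{Local matching}

Let $u$ be a place, and put $\cJ_u=\cG_u\cap J(F_u)$. Call a pair in $Z(F_u)^2$
\emph{generic} if its matrix $t$ is very regular. For $u=v$ we require in
addition that the projections of its $2k$ vectors to $W_0\cap y^\perp$ be
linearly independent. These are nonempty Zariski open conditions on the
irreducible variety $Z^2$. At finite places, smooth means locally constant.

\begin{lemma}\label{match}
Let $\Psi_u$ be a smooth function with compact support in the set of generic
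pairs in $(\cJ_ux)^2$. There is a smooth compactly supported function $\Phi_u$ on
$(\cG_ux)^2$, with $t(\supp\Phi_u)\subset t(\supp\Psi_u)$, such that
$$\int_{X_t(F_u)}h\,\Phi_u=\int_{Z_t(F_u)}h\,\Psi_u$$
for every very regular $t$ and every $\cG_u$-invariant function $h$ on
$X_t(F_u)$. If $u=v$, the same identity holds for $(\Phi_v)_j$ and $(\Psi_v)_j$,
for all $j$.
\end{lemma}

\begin{proof}
For $u\neq v$ put $M=\cG_u$, and let $\rho=t$. For $u=v$ put $M=\Spin(W_0)$. In
this case let $\rho$ send a pair $(x',x'')\in X(F_v)^2$ to the coordinates of its
vectors along $e_+$ and $e_-$, together with the matrix of inner products of the
$W_0$-components of $x'$ and $x''$.

We use two facts about a linearly independent tuple in a nondegenerate space: the
Gram map is a submersion at it, and the kernel of the differential is the tangent
space to its orbit under the orthogonal group. At a generic pair $p$, the first
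fact shows that $\rho|_{Z^2}$ is a submersion. The second shows that the kernel
of $d\rho$ on the tangent space of $X^2$ is the tangent space to $Mp$. Hence the
action map
$$M\times Z(F_u)^2\to X(F_u)^2$$
is a submersion over $\supp\Psi_u$.

Choose a smooth compactly supported probability measure on $M$, and push forward
its product with the measure defined by $\Psi_u$. The result has a smooth
compactly supported density $\Phi_u$, and the condition on supports holds. For
every continuous $\cG_u$-invariant function $H$ on $X(F_u)^2$ we get
\begin{equation}\label{weak}
\int_{X(F_u)^2}H\,\Phi_u=\int_{Z(F_u)^2}H\,\Psi_u .
\end{equation}
If $u=v$, the action of $M$ commutes with that of $a$. So $H(x',a^jx'')$ is
$M$-invariant, and \eqref{weak} holds for $(\Phi_v)_j$ and $(\Psi_v)_j$ as well.

It remains to pass to a single fibre. Let $t_0$ be very regular, and let $h$ be
an invariant function on $X_{t_0}(F_u)$. It is locally constant, since the orbits
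are open. For $t$ near $t_0$ we can write $B_t=\kappa(t)^TB_{t_0}\kappa(t)$,
where $\kappa(t)\in GL_{2k}(F_u)$ is continuous in $t$ and $\kappa(t_0)=1$. Right
multiplication by $\kappa(t)$ is a $G$-equivariant isomorphism $X_{t_0}\to X_t$.
It extends $h$ to a continuous invariant function $\tilde h$ on the nearby
fibres.

Apply \eqref{weak} to $H=\psi(t)\tilde h$, where $\psi$ is continuous and
supported near $t_0$. The two fibre integrals of $\tilde h$ are continuous
functions of $t$ near $t_0$, and they have the same integral against every
$\psi$. So they agree at $t_0$. The same argument applies to $(\Phi_v)_j$ and
$(\Psi_v)_j$.
\end{proof}

\subsection{Proof of Theorem \ref{regular}}

Fix an integer $N$ and $\varepsilon>0$. Choose a finite set of places $T$ that
contains $v$, the archimedean places and the places above $2$. Take it so large
that for $u\notin T$ the following hold.
\begin{itemize}
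\item The chosen bases span self-dual lattices $L_u$ in $W\otimes F_u$ and
$L_u\cap y^\perp$ in $y^\perp\otimes F_u$, and $\cO_u$ has mass $1$.
\item The tuples $x$ and $y$ lie in $L_u$, and $A$ and $A'$ are unimodular.
\item The group $\cG_u$ contains $\Spin(L_u)$.
\end{itemize}
For $u\notin T$ let $\phi_u$ and $\Phi_u$ be the characteristic functions of
$Z(\cO_u)$ and $X(\cO_u)^2$, normalized to have integral $1$. Put
$\Psi_u=\phi_u\otimes\phi_u$. By Lemma~\ref{density}, $Z(\cO_u)\subset\cJ_ux$ and
$X(\cO_u)\subset\cG_ux$.

Let $t\in\Mat_k(F)$ be very regular. Push forward the measures defined by
$\Phi_u$ on $X_t(F_u)$, and by $\Psi_u$ on $Z_t(F_u)$, to the discrete set
$\cG_u\backslash X_t(F_u)$. Denote the results by $\nu^X_{u,t}$ and
$\nu^Z_{u,t}$. If $t$ is not integral at $u$, both vanish.

Suppose that $t$ is integral at $u$. A pair in $Z_t(\cO_u)$ whose projection to
$y^\perp$ is primitive is also primitive in $L_u$. So Lemma~\ref{density} shows
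that both measures are within $O(q_u^{-3/2})$, in total variation, of the unit
mass at one and the same orbit. The bound is uniform in $t$, and
$\sum_uq_u^{-3/2}<\infty$. After enlarging $T$ we therefore have
\begin{equation}\label{tail}
\Bigl\|\bigotimes_{u\notin T}\nu^X_{u,t}-\bigotimes_{u\notin T}\nu^Z_{u,t}\Bigr\|
\leq\varepsilon\,\Bigl\|\bigotimes_{u\notin T}\nu^Z_{u,t}\Bigr\|
\qquad\text{for all very regular }t .
\end{equation}

For $u\in T$ the orbit $\cJ_ux$ is open in $Z(F_u)$, hence Zariski dense. So it
contains $N$ points that are pairwise generic. Choose nonnegative smooth
functions $\phi^1_u,\dots,\phi^N_u$ of integral $1$, supported in small
neighbourhoods of these points. We may assume that $\phi_u^i\otimes\phi_u^{i'}$
is supported on generic pairs for $i\neq i'$. Put
$$\phi^i=\bigotimes_{u\in T}\phi^i_u\otimes\bigotimes_{u\notin T}\phi_u
\in C_c(\cZ).$$
Let $\Pi$ and $P$ be as in Section~\ref{mixing}, for the representation
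$\pi|_\Lambda$ of $\Lambda\subset\cJ$, and put $\Theta_i=P\theta_{\phi^i}$. We
claim that
\begin{equation}\label{three}
\|\Theta_i\|\leq1,\qquad|\ip{\Theta_i}{\Theta_{i'}}|\leq\varepsilon
\quad\text{for }i\neq i'.
\end{equation}

The first inequality follows from Lemma~\ref{limit}(1), since
$|I_Z(\Psi)|\leq I^0_Z(\Psi)$ for $\Psi\geq0$.

For the second, let $\Psi=\phi^i\otimes\phi^{i'}$. For each $u\in T$ choose
$\Phi_u$ matching $\phi_u^i\otimes\phi_u^{i'}$ as in Lemma~\ref{match}, and put
$\Phi=\bigotimes_u\Phi_u\in C_c(\cX^2)$. As $T$ contains a place other than $v$,
the expansions \eqref{geom} apply.

For each $t$, the two integrals in \eqref{geom} are integrals of the same
function $h_t$ against two product measures on the set of $\cG$-orbits. The
factors at $u\in T$ coincide for every $j$, by Lemma~\ref{match}. The remaining
factors are compared in \eqref{tail}. Since $|h_t|\leq1$, summing over $t$ gives
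$$|I_X(\Phi_j)-I_Z(\Psi_j)|\leq\varepsilon\,I^0_Z(\Psi_j).$$
Let $j\to\infty$. The representation $\pi$ of $\Gamma$ is singular, so
$I_X(\Phi_j)\to0$ by Lemma~\ref{limit}(2). By Lemma~\ref{limit}(1),
$I_Z(\Psi_j)\to\ip{\Theta_i}{\Theta_{i'}}$ and $I^0_Z(\Psi_j)\to1$. This proves
\eqref{three}.

Finally, $\xi_y$ is fixed by $\Lambda$. So the constant function $\Theta$ on
$\cJ$ with value $\xi_y$ is a unit vector of $\Pi$ fixed by $P$. By \eqref{const}
and Theorem~\ref{mass}(2),
$$\ip{\Theta_i}{\Theta}=\ip{\theta_{\phi^i}}{\Theta}=f\int_{Z(\A)}\phi^i=f .$$
Together with \eqref{three} this yields
$$N^2|f|^2\leq\|\Theta_1+\dots+\Theta_N\|^2\leq N+N^2\varepsilon .$$
Since $N$ and $\varepsilon$ were arbitrary, $f=0$. This proves
Theorem~\ref{regular}, and with it Theorem A. \qed

\begin{thebibliography}{AGRS}

\bibitem[AGRS]{AGRS} A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann:
{\it Multiplicity one theorems}, Ann. of Math. \textbf{172} (2010), 1407--1434.

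\bibitem[AGS]{AGS} A. Aizenbud, D. Gourevitch, E. Sayag:
{\it $(O(V\oplus F),O(V))$ is a Gelfand pair for any quadratic space $V$ over a
local field $F$}, Math. Z. \textbf{261} (2009), 239--244.

\bibitem[BBHP]{BBHP} U. Bader, R. Boutonnet, C. Houdayer, J. Peterson:
{\it Charmenability of arithmetic groups of product type}, Invent. Math.
\textbf{229} (2022), 929--985.

\bibitem[Bek]{Bek} B. Bekka: {\it Operator-algebraic superrigidity for
$SL_n(\mathbb Z)$, $n\geq3$}, Invent. Math. \textbf{169} (2007), 401--425.

\bibitem[BH]{BH} R. Boutonnet, C. Houdayer: {\it Stationary characters on
lattices of semisimple Lie groups}, Publ. Math. IH\'ES \textbf{133} (2021),
1--46.

\bibitem[BR]{BR} M. Borovoi, Z. Rudnick: {\it Hardy--Littlewood varieties and
semisimple groups}, Invent. Math. \textbf{119} (1995), 37--66.

\bibitem[CV]{CV} I. Chatterji, T. N. Venkataramana: {\it Discrete linear groups
containing arithmetic groups}, arXiv:0905.1813.

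\bibitem[EM]{EM} A. Eskin, C. McMullen: {\it Mixing, counting, and
equidistribution in Lie groups}, Duke Math. J. \textbf{71} (1993), 181--209.

\bibitem[Ge]{Ge} Y. Ge: {\it Multiplicity one and van Dijk's conjecture for
connected complex symmetric spaces}, arXiv:2610.14540.

\bibitem[GS]{GS} T. Gneiting, Z. Sasv\'ari: {\it The characterization problem for
isotropic covariance functions}, Math. Geology \textbf{31} (1999), 105--111.

\bibitem[Haa]{Haa} U. Haagerup: {\it An example of a non nuclear $C^*$-algebra,
which has the metric approximation property}, Invent. Math. \textbf{50} (1979),
279--293.

\bibitem[HM]{HM} R. Howe, C. Moore: {\it Asymptotic properties of unitary
representations}, J. Funct. Anal. \textbf{32} (1979), 72--96.

\bibitem[LXY]{LXY} Y. Li, J. Xiao, J. Yu: {\it Regularity and the Gelfand
property for complex symmetric pairs}, arXiv:2608.18928.

\bibitem[Ols]{Ols} G. I. Olshanski: {\it Unitary representations of the
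infinite-dimensional classical groups $U(p,\infty)$, $SO_0(p,\infty)$,
$Sp(p,\infty)$ and the corresponding motion groups}, Funct. Anal. Appl.
\textbf{12} (1978), 185--195.

\bibitem[PR]{PR} V. Platonov, A. Rapinchuk: {\it Algebraic groups and number
theory}, Academic Press, 1994.

\bibitem[PT]{PT} J. Peterson, A. Thom: {\it Character rigidity for special linear
groups}, J. Reine Angew. Math. \textbf{716} (2016), 207--228.

\bibitem[Sch]{Sch} I. J. Schoenberg: {\it Positive definite functions on
spheres}, Duke Math. J. \textbf{9} (1942), 96--108.

\bibitem[Sha]{Sha} Y. Shalom: {\it Rigidity of commensurators and irreducible
lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem[SZ]{SZ} B. Sun, C.-B. Zhu: {\it Multiplicity one theorems: the
Archimedean case}, Ann. of Math. \textbf{175} (2012), 23--44.

\bibitem[W1]{W1} A. Weil: {\it Adeles and algebraic groups}, Progress in
Mathematics \textbf{23}, Birkh\"auser, 1982.

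\bibitem[W2]{W2} A. Weil: {\it Sur la formule de Siegel dans la th\'eorie des
groupes classiques}, Acta Math. \textbf{113} (1965), 1--87.

\end{thebibliography}
\end{document}
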